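\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{thm}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem*{question}{Question}
\newtheorem*{rlemma}{Reduction Lemma}
\newtheorem*{mprop}{Main Proposition}

\def\R{\mathbb{R}}
\def\Q{\mathbb{Q}}
\def\Z{\mathbb{Z}}
\def\F{\mathbb{F}}
\def\E{\mathbb{E}}
\def\epsilon{\varepsilon}
\DeclareMathOperator{\Lk}{Lk}
\DeclareMathOperator{\lk}{lk}
\DeclareMathOperator{\slk}{sl}
\DeclareMathOperator{\acn}{cr}
\DeclareMathOperator{\diam}{diam}
\def\vol{{\rm vol}}

\begin{document}

\title[The linking form of a flow is a topological invariant]{The linking form of a three-dimensional flow is a topological invariant}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Invariant measures, asymptotic linking, helicity, contact type, braids, Upsilon}
\subjclass[2020]{37C15, 57K18, 57K33}

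\begin{abstract}
We show that topological orbit equivalences between smooth flows on closed oriented three-manifolds preserve the linking number of two null-homologous invariant measures, provided that one of the two charges no orbit. The measures may be singular and the sets of rest points are arbitrary.
This answers Arnold's question on the topological invariance of helicity on every such manifold, and it shows that being of contact type is a topological property.
\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a smooth vector field, with flow $\varphi^t$, on a closed, connected, oriented $3$-manifold $M$.
Throughout, a \emph{measure} for $X$ is a finite, flow-invariant Borel measure on $\{X\neq0\}$.
A measure $\mu$ is \emph{diffuse} if no orbit has positive mass.
It is \emph{null-homologous} if its asymptotic cycle $[\mu]\in H_1(M;\R)$, which sends a closed $1$-form $\vartheta$ to $\int\vartheta(X)\,d\mu$, is zero.
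The \emph{linking number} of two measures is
\begin{equation}\label{eq:Lk}
\Lk(\mu_1,\mu_2)=\iint\omega\big(X(x),X(y)\big)\,d\mu_1(x)\,d\mu_2(y),
\end{equation}
where $\omega$ is the analog for $M$ of the Gauss linking integrand; see Section~\ref{sec:gauss}.
If $\vol$ is a positive volume form with $\iota_X\vol=d\alpha$, then $X$ is called \emph{exact}, and $\Lk(\vol,\vol)$ is its \emph{helicity} $\int\alpha\wedge d\alpha$.

An \emph{orbit equivalence} from $X$ to a smooth vector field $Y$ on $M'$ is an orientation-preserving homeomorphism $h\colon M\to M'$ that maps oriented orbits to oriented orbits.
The \emph{flux} of $\mu$ through a Borel subset $A$ of a topological transversal is $\mu(\varphi^{[0,t]}A)/t$, for small $t>0$.
We say that $h$ \emph{carries} $\mu$ to a measure $\nu$ for $Y$ if the flux of $\mu$ through $A$ always equals that of $\nu$ through $h(A)$.
This is the case, for example, if $h$ conjugates the flows and $h_*\mu=\nu$.

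This paper is about the following question.

\begin{question}
Let an orbit equivalence carry a diffuse null-homologous measure $\mu$ to $\nu$. Is $\Lk(\mu,\mu)=\Lk(\nu,\nu)$?
\end{question}

For volume-preserving conjugacies this was asked by Arnold in 1973~\cite{Arnold}; see also \cite[III, Problem~4.8]{ArnoldKhesin} and \cite[Section~1.4]{GhysICM}.
The setting of general invariant measures is that of Gambaudo and Ghys~\cite{GG97}, Contreras and Iturriaga~\cite{CI}, and Ghys~\cite{GhysRH}.
We show that the answer is yes, and that only one of the two arguments of $\Lk$ has to be diffuse.

\begin{thm}\label{thm:main}
Let an orbit equivalence between smooth vector fields carry null-homologous measures $\mu_1,\mu_2$ to measures $\nu_1,\nu_2$.
Then $\nu_1$ and $\nu_2$ are null-homologous, and if $\mu_1$ is diffuse, then
\[\Lk(\mu_1,\mu_2)=\Lk(\nu_1,\nu_2).\]
\end{thm}

The diffuseness hypothesis cannot be dropped. If $\mu$ sits on one periodic orbit, then $\Lk(\mu,\mu)$ is a multiple of the writhe of that orbit, which is not even preserved by diffeomorphisms.

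Let us compare Theorem~\ref{thm:main} with earlier work.
Arnold interpreted helicity as the average linking number of long pieces of orbits, closed up by short arcs~\cite{Arnold}.
The difficulty is that a homeomorphism can wind a short arc around the nearby orbits any number of times.
Gambaudo and Ghys overcame this for suspensions of diffeomorphisms of the disc~\cite{GG97}, and M\"uller and Spaeth treated certain flows that preserve a regular contact form~\cite{MS}.
The closest result is due to Edtmair and Seyfaddini, who proved that helicity is a topological invariant of \emph{nowhere vanishing} exact volume-preserving fields~\cite{ES}.
They leave the case of fields with zeros open.
Their proof rests on $C^0$ symplectic topology and uses the transverse area form, which a singular measure does not provide.
Theorem~\ref{thm:main} removes both restrictions. In particular, it gives the following.

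\begin{corollary}\label{cor:arnold}
On a closed oriented $3$-manifold, two smooth exact vector fields whose flows are conjugate by a volume- and orientation-preserving homeomorphism have the same helicity, whatever their zero sets.\qed
\end{corollary}

Singular measures yield more than helicity, even for volume-preserving fields without zeros.
Such a field is of \emph{contact type} if $\iota_X\vol=d\alpha$ for some $\alpha$ with $\alpha(X)>0$ everywhere. Then $\alpha$ is a contact form, and $X$ is a rescaling of its Reeb field.

\begin{corollary}\label{cor:contact}
Let $X$ and $Y$ be smooth exact vector fields without zeros, and let an orbit equivalence carry the volume of the one to the volume of the other.
If $X$ is of contact type, then so is $Y$.
\end{corollary}

Arnold also asked whether helicity extends to flows that are merely continuous. We do not address that question.

We prove Theorem~\ref{thm:main} by replacing linking numbers with a link invariant that hardly notices how the closing arcs are wound.
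For an integer $n\geq2$ and a knot $K$ in $S^3$, set
\begin{equation}\label{eq:Phi}
\Phi_n(K)=2n\,\tau(K)+n^2\,\Upsilon_K(2/n),
\end{equation}
where $\Upsilon$ is the concordance invariant of Ozsv\'ath, Stipsicz and Szab\'o and $-\tau$ is its slope at $0$~\cite{OSS}.
We extend $\Phi_n$ to null-homologous links in $M$.
It follows from work of Feller and Krcatovich~\cite{FK} that inserting a braid on $k\leq n$ strands, of any length, changes $\Phi_n$ by $O(nk)$.

To control $\Phi_n$ on more than $n$ strands, we use the idea by which Feller bounded the signature of positive braids~\cite{Feller}.
He deletes the generators in every $n$th column, which is a small part of the braid, and is left with braids on at most $n$ strands.
For $\Phi_n$ his argument gives the following.

\begin{rlemma}
If $\beta$ is a braid word with $\ell$ letters on $b$ strands, then its closure satisfies
\[|\Phi_n(\widehat\beta)|\leq2\ell+10nb.\]
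\end{rlemma}

The point is that the coefficient of $\ell$ does not depend on $n$, whereas the general bound for the effect of one saddle move on $\Phi_n$ is $2n$.
This lets us compute $\Phi_n$ on a random link $L_N$ made of a number of almost closed orbits proportional to $N$, with $n$ a small multiple of $N$.
The terms in the next statement are defined at the start of Section~\ref{sec:deduction}.

\begin{mprop}
Fix closing data for $X$. There is a constant $C$ with the following property.
Let $\mu$ be a measure whose orbits of positive mass are all marked, let $a(\mu)$ be their total mass, and let $\eta>0$.
Then there is $\delta>0$ such that, for every $\delta$-approximation of $\mu$ and every $0<\epsilon\leq\delta$, the associated links $L_N$ satisfy
\[\limsup_{N\to\infty}\;\E\left|\frac{\Phi_{\lceil\epsilon N\rceil}(L_N)}{N^2}-\Lk(\mu,\mu)\right|\leq\eta+C\,a(\mu)^2.\]
\end{mprop}

For a fixed invariant and a volume-preserving flow, results of this kind were obtained by cutting and pasting by Gambaudo and Ghys~\cite{GG01} and by Baader~\cite{Baader}.
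Here the invariant has to vary with $N$.
The plan of recovering a smooth invariant as a limit of topologically robust ones has a precedent in the work of Cristofaro-Gardiner, Humili\`ere, Mak, Seyfaddini and Smith on the Calabi invariant~\cite{CGHMSS}, although we use none of their results.

Section~\ref{sec:deduction} deduces Theorem~\ref{thm:main} and Corollary~\ref{cor:contact} from the Main Proposition.
Sections~\ref{sec:gauss} and~\ref{sec:upsilon} collect what we need about $\omega$ and $\Phi_n$, including the proof of the Reduction Lemma.
The Main Proposition is proved in Section~\ref{sec:orbits}.
Links are oriented and piecewise smooth. We write $A\lesssim B$ if $A$ is at most a constant times $B$.

\section{From asymptotic Upsilon to topological invariance}\label{sec:deduction}

Besides the Main Proposition, this section uses Lemmas~\ref{lem:integrable}, \ref{lem:action} and~\ref{lem:small}, which are proved later.

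A \emph{flow box chart} is a system of smooth coordinates in which $X$ is constant and vertical.
\emph{Closing data} for $X$ consist of finitely many disjoint compact sets $K_i$, each in the open domain of a chosen flow box chart, and finitely many periodic orbits, called \emph{marked}, each with a parametrized tubular neighborhood.

A \emph{$\delta$-loop} is either a marked orbit or a simple closed curve made of an orbit arc and a \emph{closing path}.
The closing path must lie in some $K_i$, consist of two straight segments in the chart of $K_i$, have length less than $\delta$, and make an angle less than $\delta$ with $X$.
Lengths and angles refer to a fixed Riemannian metric.

Let $\Lambda$ be a finite Borel measure on the set of $\delta$-loops. For $A\subset M$, let $\mu_\Lambda(A)$ be the $\Lambda$-integral of the time that the orbit part of a loop spends in $A$.
We call $\Lambda$ a \emph{$\delta$-approximation} of $\mu$ if the following hold.
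\begin{enumerate}
\item[(A1)] We have $\mu_\Lambda\leq\mu$, and $\mu-\mu_\Lambda$ has mass at most $\delta$.
\item[(A2)] The loops have bounded duration and lie in a compact subset of $\{X\neq0\}$. Almost every pair of loops is disjoint or consists of the same marked orbit twice.
\item[(A3)] Only finitely many classes $z\in H_1(M;\Z)$ occur, their masses $\Lambda(z)$ are rational, and $\sum\Lambda(z)z=0$ in $H_1(M;\Q)$.
\end{enumerate}
To form $L_N$, draw $N\Lambda(z)$ independent loops from each class $z$.
A marked orbit that is drawn several times is replaced by parallel copies in its tubular neighborhood. These are chosen last, as close to the orbit as we wish.
We let $N$ run through the multiples of a suitable integer, so that $L_N$ is defined and is null-homologous over $\Z$.

The following lemma lets us truncate without losing null-homology.

\begin{lemma}\label{lem:truncate}
Let $\sum v_j=0$ be an absolutely convergent series in $\R^m$, and let $J$ and $0<\delta<1$ be given.
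There are $c_j\in[0,1]$, only finitely many of them non-zero, with $\sum c_jv_j=0$ and $c_j>1-\delta$ for $j\leq J$.
If $v_j=m_jz_j$ with $m_j>0$ and $z_j\in\Q^m$, then all $c_jm_j$ can be taken rational.
\end{lemma}

\begin{proof}
Enlarge $J$ so that all $v_j$ lie in the span of $v_1,\dots,v_J$.
Set $c_j=1-\delta/2$ for $j\leq J'$ and $c_j=0$ otherwise.
For large $J'$, the sum $\sum c_jv_j$ can be made zero by changing $c_1,\dots,c_J$ by less than $\delta/2$.
For the last claim, use that rational solutions of a rational linear system are dense among its real solutions.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Split each $\mu_i$ into countably many invariant pieces: its orbits of positive mass and, for each $j$, the restriction of its diffuse part to the orbits that meet $\{|X|\geq1/j\}$ for this $j$ but no smaller one.
Split $\nu_i$ correspondingly.
We apply Lemma~\ref{lem:truncate} to the asymptotic cycles of the pieces.
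Since \eqref{eq:Lk} converges absolutely, dominated convergence reduces the equality of linking numbers to the case of finitely many pieces.

Mark the orbits of positive mass and their images under $h$. Choose tubular neighborhoods whose framings correspond under $h$.

Almost every orbit meets a fixed compact subset of $\{X\neq0\}$.
Hence there are finitely many disjoint transverse squares $S_i$, as small as we like, whose interiors together meet almost every orbit.
Indeed, cover the compact set by flow boxes and treat these in turn.
A vertical line of the current box meets the earlier squares in finitely many points.
So all its vertical lines can be caught by finitely many small horizontal squares that lie at distinct heights and avoid the earlier ones.
Thicken the squares to disjoint boxes $K_i=S_i\times[-b,b]$, so small that $h(K_i)$ lies in a flow box chart for $Y$.
The sets $K_i$ and $h(K_i)$ complete the closing data for $X$ and $Y$.
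Let $g\colon K_i\to\R$ be the composition of $h$ with the height function of the chart for $Y$. It is continuous, and it increases strictly along vertical lines.

Fix $t\in[0,1]$ and $\eta>0$, and set $\mu=\mu_1+t\mu_2$ and $\nu=\nu_1+t\nu_2$.
Let $\delta$ be small enough for the Main Proposition to apply to both $\mu$ and $\nu$.
Let $F$ be one plus the total flux of $\mu$ through the $S_i$, and choose $\epsilon\leq\delta$ with $\epsilon F\leq\eta$.

\emph{Columns.}
Using a generic dyadic grid, we cover the interior of $S_i$, minus the marked orbits, by countably many closed squares $R\subset S_i$ with disjoint interiors.
We require that $R$ misses the marked orbits, that $R$ has flux less than $\epsilon$, that $\partial R$ has flux zero, and that there are numbers $g_\pm$ with
\begin{equation}\label{eq:slab}
g(x,-b)<g_-<g(x,0)<g_+<g(x,b)\quad\text{for all }x\in R.
\end{equation}
We call $R\times[-b,b]$ a \emph{column}.

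\emph{Loops.}
Each interior point of $R$ has a neighborhood $A\subset R$ and positive times $u,u'\leq\delta/2F$ with the following properties for all $x,x'\in A$.
The straight segment from $x'$ to $\varphi^u(x)$ lies in the interior of the column.
The straight segment, in the chart for $Y$, from $h(x')$ to $\varphi_Y^{u'}(h(x))$ lies in the image of the part of that interior where $g_-<g<g_+$.
Both segments satisfy the bounds on length and angle required of closing paths.
To achieve this, choose first $u,u'$ and then $A$.

Cover the interiors of the squares $R$ by a sequence $A_1,A_2,\dots$ of such sets, and remove from $A_j$ the orbits that meet an earlier one.
For almost every remaining $x\in A_j$, let $x'$ be its first return to $A_j$.
Let $\gamma$ consist of the orbit from $\varphi^u(x)$ to $x'$ and the first segment above.
Let $\gamma'$ consist of the orbit from $\varphi_Y^{u'}(h(x))$ to $h(x')$ and the second.
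We displace the midpoints of both segments by tiny random vectors.
Then the loops are almost surely simple, and two independent ones are almost surely disjoint, since the flux has no atoms in $A_j$.
Distribute $x$ according to the flux, and add each marked orbit, paired with its image and weighted by its flux.
This defines a finite measure $\Lambda_0$ on pairs $(\gamma,\gamma')$ of $\delta$-loops, with $h_*[\gamma]=[\gamma']$.

By Kac's formula, the orbit arcs from $x$ to $x'$ together with the marked orbits sweep out exactly $\mu$, and their images sweep out $\nu$.
On a flow box a closed $1$-form has a primitive $f$, and $f(x)-f(x')$ has integral zero because the return map preserves flux.
Hence
\begin{equation}\label{eq:cycle}
\int[\gamma]\,d\Lambda_0=[\mu]\quad\text{and}\quad\int[\gamma']\,d\Lambda_0=[\nu].
\end{equation}
The construction of $\Lambda_0$ did not use null-homology. Applied to each piece of the original $\mu_i$, it shows that $[\nu_i]=h_*[\mu_i]=0$, which is the first claim of the theorem.

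Divide the pairs into countably many sets, on each of which $[\gamma]$ is constant and the bounds in (A2) hold for both loops.
By \eqref{eq:cycle} and Lemma~\ref{lem:truncate}, we can reweight these sets so that the $\gamma$ form a $\delta$-approximation of $\mu$ and the $\gamma'$ form one of $\nu$.
Drawing pairs gives random links $L_N\subset M$ and $L_N'\subset M'$.

\emph{Comparison.}
We include the index of the column of $x$ in the division just made, so that only finitely many columns contain closing paths.
Set $n=\lceil\epsilon N\rceil$.
By the law of large numbers, with probability tending to one, $L_N$ passes at most $n$ times through each of these columns and at most $FN$ times through all of them together.

Disregard for a moment the parallel copies of marked orbits.
Then $L_N$ and $h^{-1}(L_N')$ agree outside these columns, and $L_N$ meets each column in a braid.
Reparametrize each vertical line of a column by $g$, followed by the piecewise linear map that sends $g(x,-b),g_-,g_+,g(x,b)$ to $-b,-b/2,b/2,b$.
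Near the side walls, which the links avoid, interpolate linearly to the identity.
This homeomorphism of the column fixes its boundary, and by \eqref{eq:slab} it turns $h^{-1}(L'_N)$ into a continuous braid.
A further level-preserving homeomorphism makes that braid polygonal.

We obtain a link that differs from $L_N$ by braids in the columns and is mapped to $L'_N$ by an orientation-preserving homeomorphism.
By Moise's theorem~\cite{Moise}, it has the same smooth link type as $L'_N$.
This remains true with the parallel copies restored, because the framings correspond.
Lemma~\ref{lem:small}, applied to each column, gives
\[|\Phi_n(L_N)-\Phi_n(L_N')|\lesssim nFN\lesssim\eta N^2,\]
with absolute constants.

Now apply the Main Proposition to $X$ and to $Y$, and let $\eta$ tend to zero.
The closing data do not depend on $t$, and $a(\mu)=t\,a(\mu_2)$ and $a(\nu)=t\,a(\nu_2)$. Therefore
\[\big|\Lk(\mu_1+t\mu_2,\mu_1+t\mu_2)-\Lk(\nu_1+t\nu_2,\nu_1+t\nu_2)\big|\lesssim t^2\]
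for all $t\in[0,1]$.
The difference on the left is a polynomial in $t$, so its linear coefficient vanishes. Since $\Lk$ is symmetric, this proves the theorem.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:contact}]
Let $\iota_X\vol=d\alpha$. McDuff's criterion~\cite[Theorem~5.2]{McDuff} says that $X$ is of contact type if and only if $\int\alpha(X)\,d\mu>0$ for all non-zero null-homologous measures $\mu$.
By Lemma~\ref{lem:action}, this integral is $\Lk(\vol,\mu)$.
In the absence of zeros, measures correspond to transverse measures of the orbit foliation, so $h$ induces a bijection between the measures for $X$ and those for $Y$.
Now apply Theorem~\ref{thm:main} to $h^{-1}$, with the volume as first measure.
\end{proof}

\section{Gauss forms and crossing numbers}\label{sec:gauss}

Blow up $M\times M$ by replacing the diagonal with its unit normal bundle.
A \emph{Gauss form} is a smooth $2$-form $\omega$ on the resulting compact manifold that changes sign when the two factors are exchanged and satisfies $\int_{L\times L'}\omega=\lk(L,L')$ for all disjoint, rationally null-homologous links $L,L'$.
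In \eqref{eq:Lk}, it is evaluated on the vectors $(X(x),0)$ and $(0,X(y))$.

We recall the construction; compare~\cite{BC}.
Off the diagonal, a Thom form of the diagonal equals $d\psi$, where $\psi$ is a cut-off global angular form.
By the K\"unneth formula, the Thom form also equals $\sum\alpha_i(x)\wedge\beta_i(y)+d\psi'$, where the $\alpha_i,\beta_i$ are closed and $\psi'$ is smooth on $M\times M$.
Stokes' theorem on $S\times L'$, where $\partial S=L$, shows that $\pm(\psi-\psi')$ computes linking numbers. It remains to antisymmetrize.
All our arguments work for every choice of $\omega$. So the numbers in Theorem~\ref{thm:main} do not depend on this choice, as one sees by taking $h$ to be the identity.

Over a chart of $M$, the blow-up has coordinates $x$, $|x-y|$ and $\theta=(x-y)/|x-y|$.
If $y$ is fixed and $x$ runs along an arc, then
\begin{equation}\label{eq:radial}
\text{length of the path of }\theta\;\leq\;\pi+\text{total curvature of the arc}.
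\end{equation}
This follows from Crofton's formula and Rolle's theorem: between two intersections with a plane through $y$, the arc is somewhere parallel to that plane.

\begin{lemma}\label{lem:integrable}
The integral $\int_0^1|\omega(X(\varphi^tx),X(y))|\,dt$ is bounded independently of $x$ and $y$. In particular, \eqref{eq:Lk} converges absolutely.
\end{lemma}

\begin{proof}
We may evaluate $\omega$ on $(X,0)$ and $(X,X)$ instead.
In the blow-up, the second vector has bounded length because $X$ is Lipschitz, and the first has length $\lesssim1+|\partial_t\theta|$.
The direction of $X$ turns along orbits at a rate of at most $\|DX\|$, so \eqref{eq:radial} gives the bound.
The last claim follows from the invariance of $\mu_1$.
\end{proof}

\begin{lemma}\label{lem:action}
If $\iota_X\vol=d\alpha$ and $\mu$ is null-homologous, then $\Lk(\vol,\mu)=\int\alpha(X)\,d\mu$.
\end{lemma}

\begin{proof}
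Integrating \eqref{eq:Lk} over $x$ first gives $\int\beta(X)\,d\mu$ for a smooth $1$-form $\beta$.
Writing $\alpha=\sum f_i\,dg_i$ exhibits $d\alpha$ as an integral of null-homologous links, namely of the regular fibers of the maps $(f_i,g_i)\colon M\to\R^2$.
Thus $\int_{\partial S}\beta=\int_Sd\alpha$ for every surface $S$, and $\beta-\alpha$ is closed.
\end{proof}

For arcs $e,f$ with disjoint interiors in a chart, let $\acn(e,f)$ be the number of crossings between their projections, averaged over all directions.
Up to a constant factor, this is the area swept out by $\theta$ on $e\times f$. It does not change when the chart is rescaled.

\begin{lemma}\label{lem:crossings}
For arcs of bounded length and bounded total curvature, we have $\int_{e\times f}|\omega|\lesssim1+\acn(e,f)$.
If $\acn(e,f)$ is bounded, then it stays bounded under coordinate changes that are $C^3$-bounded together with their inverses.
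It is bounded in the following cases.
\begin{enumerate}
\item[(i)] Both arcs are semialgebraic of bounded complexity; for example, both are straight.
\item[(ii)] Both arcs have bounded curvature, and each tangent line of $e$ makes an angle of at least $10^\circ$ with each tangent line of $f$.
\end{enumerate}
\end{lemma}

\begin{proof}
In arc length parameters $u,v$, a bounded $2$-form on the blow-up restricts to $e\times f$ with density
\[\lesssim1+|\partial_u\theta|+|\partial_v\theta|+|\partial_u\theta\times\partial_v\theta|.\]
Together with \eqref{eq:radial}, this gives the first claim.
For the second, apply the same estimate to the pull-back of the area form of $S^2$ by the map $\theta$ of the other chart.
In case (i), a generic projection has boundedly many crossings.
In case (ii), $e(u)-f(v)$ parametrizes a surface of bounded size and curvature, and $\acn(e,f)$ is a constant times the absolute solid angle under which it is seen from the origin.
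This is bounded, by the classical estimate for double layer potentials.
\end{proof}

\section{Upsilon of links and braids}\label{sec:upsilon}

In this section we extend $\Phi_n$ to links in $M$ and prove the Reduction Lemma. All implied constants are absolute.

The invariants $\tau$ and $\Upsilon(t)$ are concordance homomorphisms that change sign under mirroring~\cite{OSS}.
For torus knots, \cite[Proposition~6.3]{OSS} and \cite[Corollary~2.3]{FK} give
\begin{equation}\label{eq:torus}
\Upsilon_{T(b,kb+1)}(t)=-k\Big(i(i+1)+\tfrac12b(b-1-2i)t\Big)\quad\text{for }t\in\big[\tfrac{2i}b,\tfrac{2i+2}b\big].
\end{equation}
We regard links in $S^3$ as \emph{local} links in $M$ by placing them in a ball.
The next lemma is proved in the way Zemke bounds $\Upsilon$ in rational homology spheres~\cite{ZemkeGr}. For $\tau$, see Hedden and Raoux~\cite{HR}.

\begin{lemma}\label{lem:genus}
If local knots $K_0,K_1$ are joined by a connected cobordism $\Sigma\subset M\times[0,1]$ of genus $g$, then $|\Upsilon_{K_0}(t)-\Upsilon_{K_1}(t)|\leq tg$ for $t\in[0,1]$, and $|\tau(K_0)-\tau(K_1)|\leq g$.
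\end{lemma}

\begin{proof}
Fix a torsion spin$^c$ structure on $M$.
Let $C(K)$ be the knot Floer complex of $K\subset M$ over $\F_2[U,V]$, with its Maslov gradings ${\rm gr}_w$ and ${\rm gr}_z$.
For $t=p/q>0$, substitute $U=v^{2-t}$ and $V=v^t$ to obtain a complex over $\F_2[v^{1/q}]$, graded by $(1-\frac t2){\rm gr}_w+\frac t2{\rm gr}_z$.
Let $u(K)$ be the largest degree of a homogeneous non-torsion homology class.
For $M=S^3$, this is $\Upsilon_K(t)$.
For the unknot $O\subset M$, such classes exist because $HF^\infty$ is non-zero in torsion spin$^c$ structures, a consequence of~\cite[Theorem~10.1]{OSprop}.
The K\"unneth formula~\cite[Theorem~7.1]{OSknots} gives $u(K)=u(O)+\Upsilon_K(t)$ for local $K$.

Decorate $\Sigma$ so that its $w$-region is a strip from $K_0$ to $K_1$.
By \cite[Theorem~1.4]{ZemkeGr}, the induced map $C(K_0)\to C(K_1)$ has bidegree $(0,-2g)$.
Here we use that the Euler characteristic and the signature of $M\times[0,1]$ vanish, and that so does the class dual to $\Sigma$ in $H^2(M\times[0,1])\cong H_1(M)$.
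By \cite[Theorem~C]{ZemkeF}, setting $V=1$ gives the Heegaard Floer map of the product cobordism with a path, which is a homotopy equivalence.
By homogeneity, our map becomes a homotopy equivalence when $V$ is inverted.
It therefore preserves non-torsion classes after the substitution, and $u(K_1)\geq u(K_0)-tg$.
Exchanging the two knots proves the first claim for rational $t$, and hence for all $t$.
Dividing by $t$ and letting $t\to0$ proves the second.
\end{proof}

For non-empty links $L,L'\subset M$ that are null-homologous over $\Z$, let $d(L,L')$ be the least value of $-\chi$ over cobordisms in $M\times[0,1]$ all of whose components meet both ends.
This is a pseudometric, and Lemma~\ref{lem:genus} says that \eqref{eq:Phi} is $2n$-Lipschitz on local knots.
We extend it by
\[\Phi_n(L)=\inf_{K\text{ local}}\big(\Phi_n(K)+2n\,d(K,L)\big),\qquad\Phi_n(\emptyset)=0.\]
The extension is invariant under orientation-preserving diffeomorphisms, and an oriented saddle move changes it by at most $2n$.

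\begin{lemma}\label{lem:cut}
\emph{(i)} If $J$ is a link in $S^3$ with $c$ components, placed in a ball disjoint from $L$, then $|\Phi_n(L\sqcup J)-\Phi_n(L)-\Phi_n(J)|\leq6nc$.

\emph{(ii)} Let $L,L'$ agree outside a ball $B$ and meet $B$ in tangles with at most $k$ components.
Place $B$ in $S^3$, and let $J,J'$ be obtained by closing the two tangles in the same way outside $B$. Then
\[\big|\Phi_n(L)-\Phi_n(L')-\Phi_n(J)+\Phi_n(J')\big|\lesssim nk.\]
\end{lemma}

\begin{proof}
(i) Suppose first that $J$ is a knot. We may assume that $L\neq\emptyset$.
Given a cobordism from $L$ to a local knot $K$, carry $J$ along an arc in its complement and then form $K\#J$.
This shows that $\Phi_n(L\sqcup J)\leq\Phi_n(L)+\Phi_n(J)+2n$.
Apply the same inequality to $L\sqcup J$ and the concordance inverse $-J$.
Since $d(L\sqcup J\sqcup-J,L)\leq2$, we get $\Phi_n(L)\leq\Phi_n(L\sqcup J)-\Phi_n(J)+6n$.
A general $J$ becomes a knot after $c-1$ saddle moves, which adds at most $4n(c-1)$ to the error.

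(ii) Join the incoming to the outgoing endpoints by disjoint arcs in $\partial B$.
Saddle moves along these arcs split each of the four links into a part inside $B$, with at most $k$ components, and a part outside $B$.
Apply (i) four times. The contributions of the parts cancel in pairs.
\end{proof}

\begin{lemma}\label{lem:small}
Every braid $\beta$ on $k\leq n$ strands satisfies $|\Phi_n(\widehat\beta)|\leq4nk$.
If two links agree outside a cylinder and meet it in braids on $k\leq n$ strands, then their values of $\Phi_n$ differ by $\lesssim nk$.
\end{lemma}

\begin{proof}
We follow~\cite{FK}. After at most $k-1$ saddle moves, $\widehat\beta$ is a knot. Let $e$ be the exponent sum of $\beta$, and let $f$ be either $\tau$ or $-\frac n2\Upsilon(2/n)$.
Since $2/n\leq2/k$, formula \eqref{eq:torus} gives $f(T(k,mk+1))=mk(k-1)/2$.
For large $m$, appending $(mk+1)(k-1)-e$ positive generators to $\beta$ produces the standard braid of this torus knot.
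Hence $f(\widehat\beta)\geq(e-k+1)/2$.
The mirror image gives $f(\widehat\beta)\leq(e+k-1)/2$.
So the two choices of $f$ differ by at most $k-1$, which proves the first claim. The second follows from Lemma~\ref{lem:cut}(ii).
\end{proof}

\begin{lemma}\label{lem:twist}
Let $\beta$ be a braid on $m$ strands that is a half twist, or in which one group of parallel strands crosses over another. If $e$ is its exponent sum, then $|\Phi_n(\widehat\beta)-e|\lesssim nm$.
\end{lemma}

\begin{proof}
Write $m=ni+j$ with $0\leq j<n$. Formula \eqref{eq:torus} gives
\[\Phi_n(T(m,m+1))=2nmi-n^2i(i+1)=m^2-j^2-n^2i,\]
which is within $nm$ of $m^2$. Deleting $m-1$ generators gives the estimate for the full twist.
The closure of a product of two $m$-braids is $m$ saddle moves away from the split union of their closures.
So, by Lemma~\ref{lem:cut}(i), $\Phi_n$ is a quasi-morphism on $m$-braids, of defect $\lesssim nm$.
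This gives the estimate for half twists of either sign.
A crossing of two groups is a product of three half twists: one on all strands, and an opposite one on each group.
\end{proof}

\begin{proof}[Proof of the Reduction Lemma]
Sort the letters of $\beta$ by the residue modulo $n$ of the index of the generator.
Some residue occurs at most $\ell/n$ times.
Deleting these letters takes at most $\ell/n$ saddle moves, so it changes $\Phi_n$ by at most $2\ell$.
What remains is a split union of closed braids on $b_j\leq n$ strands, with $\sum b_j=b$.
By Lemmas~\ref{lem:cut}(i) and~\ref{lem:small}, it has $|\Phi_n|\leq\sum(6nb_j+4nb_j)=10nb$.
\end{proof}

\section{Upsilon of almost closed orbits}\label{sec:orbits}

For a framed null-homologous link $L$, let $\slk(L)$ be the linking number of $L$ with its push-off, and set
\[\Psi(L)=\Phi_n(L)-\slk(L).\]
Lemma~\ref{lem:cut}(ii) also holds for $\Psi$, if the framings agree outside $B$.
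Indeed, $\slk(L)-\slk(L')=\slk(J)-\slk(J')$, because cycles inside $B$ do not link cycles outside $B$.

We prove the Main Proposition by showing that $\slk(L_N)$ is close to $N^2\Lk(\mu,\mu)$ and that $\Psi(L_N)$ is small.
For the latter, we first gather nearby orbits into flat bands. This happens in thin flow tubes, where the Reduction Lemma bounds the cost.
Near the zeros of $X$ there are many small bands, so we then merge bands, one scale at a time, until boundedly many remain.
The next two lemmas provide these two kinds of moves.

\begin{lemma}\label{lem:monotone}
Let $L,L'$ agree outside a set $B$ that is a convex body in some chart.
Suppose that, in a linear projection, each of $L\cap B$ and $L'\cap B$ consists of $k$ upward oriented Lipschitz graphs over the vertical axis, has at most $\ell$ crossings, and has the blackboard framing. Then
\[|\Psi(L)-\Psi(L')|\lesssim\ell+k^2+nk.\]
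\end{lemma}

\begin{proof}
We may assume that the endpoints have distinct heights.
From each endpoint, leave $B$ along the direction of projection.
Continue almost horizontally, in front of $B$ or behind it, to a vertical line of its own to the right of $B$.
Follow that line downwards for an incoming strand and upwards for an outgoing one.
Each of the $2k$ almost horizontal pieces crosses each strand at most once.
So both tangles become braids on $k$ strands with at most $\ell+2k^2$ letters.
Close them, and apply Lemma~\ref{lem:cut}(ii) and the Reduction Lemma.
\end{proof}

A \emph{ribbon surface} is an embedded compact oriented surface, decomposed into discs and bands.
It \emph{carries} a link contained in it if the link meets each band in equally oriented parallel strands and each disc in arcs.
Such a link is framed by the surface. Its \emph{weight} is the total number of strands in the bands.

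\begin{lemma}\label{lem:ribbon}
\emph{(i)} If $S\subset M$ carries a null-homologous link $L$ of weight $k$, then $|\Psi(L)|\leq Cnk$, where $C$ depends only on the homeomorphism type of $(M,S)$.

\emph{(ii)} Let $S,S'$ agree outside a ball $B$ whose boundary meets them only in cross-cuts of bands. Let them carry null-homologous links $L,L'$ that agree outside $B$ and have weight at most $k$ inside $B$.
Then $|\Psi(L)-\Psi(L')|\leq Cnk$, where $C$ depends only on the homeomorphism type of $(B,S\cap B,S'\cap B)$.

Homeomorphism types include the decompositions into discs and bands.
\end{lemma}

\begin{proof}
We first prove (i) for $M=S^3$.
Fix a diagram of $S$ in which the discs are flat and disjoint and the bands have finitely many crossings and half twists.
At each of these, a number of saddle moves equal to the number of strands involved splits off a closed braid as in Lemma~\ref{lem:twist} and leaves parallel strands behind.
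What remains is an unlink with at most $Ck$ components.
Hence $\Phi_n(L)$ is within $Cnk$ of the writhe of the diagram, and the writhe is within $Ck$ of $\slk(L)$.

For (ii), place $B$ in $S^3$ and join all cross-cuts by bands to a single disc outside $B$.
As many strands enter this disc as leave it, so they can be joined there without crossings.
Now use Lemma~\ref{lem:cut}(ii) and the case just proved.

For (i) in general, fix a triangulation of $M$ whose $1$-skeleton contains a spine of $S$. Extend $S$ to a ribbon surface along the whole $1$-skeleton.
The simplicial cycle of $L$ bounds an integral $2$-chain whose coefficients have absolute value at most $Ck$.
Subtract the boundary of this chain, one triangle at a time.
Each step changes the link only in a ball around the triangle, and all weights stay below $Ck$.
We arrive at the empty link, so (ii) gives the claim.
\end{proof}

By Hardt's triviality theorem~\cite[Chapter~9]{BCR}, configurations of semialgebraic sets of bounded complexity have finitely many homeomorphism types.
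So the constants in Lemma~\ref{lem:ribbon} are uniform over such configurations.

\begin{proof}[Proof of the Main Proposition]
Realize $M$ as a non-singular algebraic subset of some $\R^d$~\cite[Chapter~14]{BCR}, with the induced metric.
The nearest-point retraction $\Pi$ onto $M$ is semialgebraic. From now on, a \emph{segment} is the image under $\Pi$ of a short straight segment near $M$.

Fix a time $T>0$ that is small in terms of $M$, $X$ and the closing data, and set
\[s(x)=T|X(x)|.\]
The Lipschitz constant of $s$ is $O(T)$.
On the ball of radius $100s(p)$ about a point $p$ with $X(p)\neq0$, rescaled by $1/s(p)$, the field $X/|X(p)|$ is $O(T)$-close to a constant field in $C^3$.
So there is a flow box chart centered at $p$ that, after rescaling, is almost an isometry, uniformly in $p$. We call it the \emph{standard chart} at $p$.

We use a small parameter $\kappa$, and we take $\delta$ to be much smaller than $\kappa$. Let $n=\lceil\epsilon N\rceil$.
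Constants $C$, and those implied by $\lesssim$, are independent of $\mu,\kappa,\Lambda,n$ and $N$.
Constants $C_\kappa$ may also depend on $\kappa$ and $\mu$. The constant in $O(N)$ may depend on everything except $N$.

The orbit part of a $\delta$-loop lasts longer than $T$, since otherwise its direction would be almost constant and the loop could not close.
Cut it into pieces of duration between $T$ and $2T$, and attach the closing path to the last piece.
We call the resulting pieces \emph{arcs}, and their endpoints \emph{nodes}.
On an arc $\alpha$, the function $s$ is almost constant. We write $s(\alpha)$, or just $s$, for one of its values.
The length of $\alpha$ is comparable to $s$, and closing paths are shorter than $\kappa s/100$.
By (A1), the expected number of arcs of $L_N$ is at most $N\mu(M)/T$.

Let $Z_\kappa$ be the set of pairs $(x,y)$ for which $\varphi^{[-30T,30T]}(x)$ and $\varphi^{[-30T,30T]}(y)$ come within $\sqrt\kappa\,s(x)$ of each other. Set $p(\kappa)=(\mu\times\mu)(Z_\kappa)$.
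As $\kappa\to0$, the sets $Z_\kappa$ decrease to a set of pairs that lie on a common orbit. Hence
\begin{equation}\label{eq:p}
\lim_{\kappa\to0}p(\kappa)\leq a(\mu)^2.
\end{equation}
Call two arcs \emph{close} if the product of their orbit parts lies in $Z_\kappa$. For this purpose, copies of a marked orbit are identified with the orbit.
By (A1) and (A2), the number $P$ of ordered close pairs satisfies
\begin{equation}\label{eq:close}
\E P\lesssim p(\kappa)N^2+O(N).
\end{equation}

The links in Steps 1 to 3 have length and total curvature $O(N)$, and we give them framings of total rotation $O(N)$.
The choice of such a framing affects $\slk$ only by $O(N)$.

\medskip\noindent\emph{Step 1: the self-linking number.}
Let the push-off of $L_N$ tend to $L_N$.
In the blow-up, the product of the two links converges to $L_N\times L_N$ together with annuli in the boundary, swept out by the half circles from the tangent through the framing to the opposite tangent.
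These annuli have area $O(N)$. So, as in C\u{a}lug\u{a}reanu's formula,
\[\slk(L_N)=\int_{L_N\times L_N}\omega+O(N).\]
Each pair of arcs contributes $\lesssim1$.
For orbit parts this is Lemma~\ref{lem:integrable}.
For closing paths, and for two copies of a marked orbit, it follows from Lemma~\ref{lem:crossings}(i), applied in the charts of the closing data.

Pairs of copies of the same marked orbit thus contribute $\lesssim a(\mu)^2N^2$.
Up to an error of that size, the law of large numbers shows that the orbit parts contribute $N^2\Lk(\mu_\Lambda,\mu_\Lambda)+o(N^2)$ in mean, where $\Lk$ stands for the integral \eqref{eq:Lk}.
By (A1) and absolute convergence, $\Lk(\mu_\Lambda,\mu_\Lambda)$ tends to $\Lk(\mu,\mu)$ as $\delta\to0$, uniformly in $\Lambda$.
Finally, $s$ is bounded below on the $K_i$. So a closing path has distance $\gtrsim\kappa$ from every arc that is not close to its own arc, and such a pair contributes at most $C_\kappa\delta$.
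With \eqref{eq:close}, we obtain
\begin{equation}\label{eq:sl}
\limsup_{N\to\infty}\E\Big|\frac{\slk(L_N)}{N^2}-\Lk(\mu,\mu)\Big|\lesssim p(\kappa)+a(\mu)^2+o_\delta(1),
\end{equation}
where $o_\delta(1)\to0$ as $\delta\to0$, for fixed $\kappa$ and $\mu$.

\medskip\noindent\emph{Step 2: ribbon surfaces.}
Let $r_0=c\kappa$, where $c>0$ is a small constant depending on $M$; we may assume that $s$ is much smaller than $c$.
Take a uniformly random translate of the grid of side $r_0$ in $\R^d$, together with its dyadic subdivisions.
A \emph{cell} is a dyadic cube $Q$ that contains a node and is maximal with the property that $\diam Q\leq\kappa s/100$ on $Q\cap M$.
By maximality, the side of a cell is comparable to $\kappa s$.

A family $\mathcal P$ of disjoint dyadic cubes that covers the nodes defines a weighted directed graph.
Its vertices are the cubes. For $Q\neq Q'$, the weight of the edge from $Q$ to $Q'$ is the number of arcs that start in $Q$ and end in $Q'$.
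We omit edges of weight zero and isolated vertices.
At each vertex, the incoming weight equals the outgoing weight.

For each edge $e$ between two cells, we define a \emph{core}.
Choose one of the arcs counted by $e$, and remove a piece of length $\kappa s$ from each end.
Inscribe a polygon with sides comparable to $\kappa s$ in the rest.
Translate it by $\kappa s\,\xi_e+v_e$ and apply $\Pi$.
Here $\xi_e$ is a unit tangent vector of $M$ orthogonal to $X$ at the start of the arc, and the $v_e$ are independent and uniform in the ball of radius $\kappa s/100$ in $\R^d$.
A core has total curvature $\lesssim1$ and makes an angle $\lesssim\kappa$ with $X$.
It lies within $C\kappa s$ of every arc counted by $e$.

We realize the graph of $\mathcal P$ in $M$ as follows.
A vertex $Q$ becomes a segment $I_Q$ that points almost along $X$ and lies within $\diam Q$ of a node in $Q$.
An edge from $Q$ to $Q'$ runs from the end of $I_Q$ to the start of $I_{Q'}$.
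If $Q$ and $Q'$ are both cells, it consists of its core and two short segments. Otherwise it is a single segment.

Thicken each segment to a thin ruled strip between two crossbars, using the direction $\xi_e$ for the crossbars along a core.
The strips of the $I_Q$ are the discs. Incoming bands are attached to disjoint intervals of the bottom crossbar, and outgoing bands to disjoint intervals of the top one.
This gives a ribbon surface $S(\mathcal P)$ whose discs and bands are semialgebraic of complexity at most $C_\kappa$.
It carries a link $L(\mathcal P)$ with the given weights, made of segments, in which each disc joins incoming to outgoing strands in order.

Only finitely many cubes and edges occur. We make all choices for them once, in general position and with very thin strips, so that the surfaces and links below are embedded.

\medskip\noindent\emph{Step 3: gathering the orbits.}
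Let $\mathcal P_0$ be the family of cells. We pass from $L_N$ to $L(\mathcal P_0)$ in two rounds.
In the first round, each arc is replaced by a strand of its own along the appropriate core, joined to its two nodes by short segments.
By the choice of $\xi_e$, these segments make angles between $30^\circ$ and $60^\circ$ with $X$.
In the second round, for each cell $Q$, the short segments at the nodes in $Q$ are replaced by the part of $L(\mathcal P_0)$ that joins the same strands through the disc of $Q$.

We carry out each round tube by tube.
Choose a maximal family of arcs whose $\kappa s$-neighborhoods are disjoint.
Assign every arc to a member of the family whose neighborhood meets its own. Assign every cell to the same member as some arc that starts in it.
The replacements assigned to a member take place in a \emph{tube} $U$, by which we mean a vertical cylinder of radius $C\kappa s$ and duration $20T$ in the standard chart at a point of that member.
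By (A2), the number of tubes is bounded independently of $N$.

Let $k_U$ be the number of arcs within $C'\kappa s$ of $U$, where the constant $C'$ is large enough to include all arcs whose replacements can meet the tube of twice the radius.
Any two of these arcs are close.
Each arc is counted for $\lesssim1$ tubes.
Indeed, the neighborhoods of the corresponding members are disjoint, have volume comparable to $\kappa^2s^3$, and lie in a common cylinder of volume $\lesssim\kappa^2s^3$.
Therefore
\begin{equation}\label{eq:tubes}
\sum_Uk_U^2\lesssim P\quad\text{and}\quad\E\sum_Uk_U\leq C_\kappa N.
\end{equation}

At every stage, the link near $U$ consists of $\lesssim k_U$ pieces of three kinds: smooth pieces of $L_N$, short segments, and strands along cores.
The horizontal projection of each piece has length $\lesssim\kappa s$.
By the coarea formula, we can enlarge the radius of $U$ by a factor of at most two so that the link meets $U$ in $\lesssim k_U$ strands.
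Project along a random direction $w$ within $10^\circ$ of the horizontal.
All pieces become upward oriented Lipschitz graphs $y=f(u)$, and $f$ has total variation $\lesssim\kappa s$.

We claim that any two pieces have $\lesssim1$ crossings, on average over $w$ and the $v_e$.
We use Lemma~\ref{lem:crossings} to change charts.

\textbullet\quad Two pieces of $L_N$ are straight in a common chart, which is either the standard chart or a chart of the closing data. Here a copy of a marked orbit may be replaced by the orbit, unless the other piece is a copy of the same orbit. So Lemma~\ref{lem:crossings}(i) applies.

\textbullet\quad A piece of $L_N$ and a short segment occur together only in the first round. There Lemma~\ref{lem:crossings}(ii) applies.

\textbullet\quad For two short segments, Lemma~\ref{lem:crossings}(i) applies in the chart given by projection to a tangent space of $M$. The same holds for a short segment and a strand along a core, since only $\lesssim1$ segments of the strand overlap with it in height.

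\textbullet\quad Two strands along the same core cross once each time the tangent plane of their thin band turns through $w$. The normal of this plane traces a path of length $\lesssim1$, because the core has total curvature $\lesssim1$ and is almost orthogonal to $\xi_e$. Crofton's formula gives the claim.

\textbullet\quad It remains to treat a strand along the core of $e$, paired with a piece of $L_N$ or with a strand along another core. As the bands are very thin, we may replace strands by cores. The second piece is then a graph $y=f(u)$ that does not depend on $v_e$. Let $v_e$ vary along a line in the $y$-direction, with parameter $\lambda$. The core is a graph $y=f_e(u,\lambda)$ with $\partial_\lambda f_e\geq\frac12$ and $|\partial_uf_e|\lesssim\kappa$. So the equation $f_e(u,\lambda)=f(u)$ determines $\lambda$ as a function of $u$, and
\[\int\#\{\text{crossings}\}\,d\lambda=\int\Big|\frac{d\lambda}{du}\Big|\,du\lesssim\int\big(\kappa+|f'(u)|\big)\,du\lesssim\kappa s.\]
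Since $v_e$ is uniform in a ball of radius $\kappa s/100$, the claim follows from Fubini's theorem.

By the claim and Lemma~\ref{lem:monotone}, the moves in $U$ change $\Psi$ on average by $\lesssim k_U^2+nk_U$, plus $O(N)$ for adjusting the framing.
Summing with \eqref{eq:close} and \eqref{eq:tubes}, we get
\begin{equation}\label{eq:gather}
\E\big|\Psi(L_N)-\Psi(L(\mathcal P_0))\big|\lesssim p(\kappa)N^2+C_\kappa nN+O(N).
\end{equation}
The surface framing of $L(\mathcal P_0)$ has total rotation $O(N)$, so we may use it here. From now on, all links have the surface framing.

\medskip\noindent\emph{Step 4: merging the bands.}
List the dyadic cubes that strictly contain a cell, in order of increasing size.
Starting from $\mathcal P_0$, go through the list, and at the turn of $Q$ replace the current cubes inside $Q$ by $Q$.

Consider the turn of a cube $Q$ of side $r$.
Every current cube has side at least $r/2$, and it is either a cell or has side at most $r$.
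Hence each current edge, with its two discs, lies within $C(s(\alpha)+r)$ of every arc $\alpha$ that it counts.
Since $Q$ strictly contains a cell, we have $s\lesssim r/\kappa$ on $Q\cap M$.
So the surface and the link change only inside a ball $B$ of radius $Cr/\kappa$ about a node in $Q$. This is an embedded ball because $c$ is small, and we take its radius to be generic.

Suppose that an edge or one of its discs meets $B$, before or after the move, and that the edge counts an arc $\alpha$.
As the Lipschitz constant of $s$ is small, we get $s(\alpha)\leq Cr/\kappa+\frac12s(\alpha)$.
Thus $\alpha$ has the following three properties:
\begin{equation}\label{eq:active}
\begin{gathered}
s(\alpha)\lesssim r/\kappa,\qquad\operatorname{dist}(\alpha,Q)\lesssim r/\kappa,\\
\text{its nodes lie in different dyadic cubes of side }r/2.
\end{gathered}
\end{equation}
By the first two, at most $C_\kappa$ discs and bands meet $B$.
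So Lemma~\ref{lem:ribbon}(ii) applies with a uniform constant. The move changes $\Psi$ by at most $C_\kappa nk_Q$, where $k_Q$ is the number of arcs that satisfy \eqref{eq:active}.

For a fixed side $r$, a given arc is counted in at most $C_\kappa$ of the numbers $k_Q$.
The random grid separates its nodes with probability $\lesssim s(\alpha)/r$.
Its expected contribution to $\sum_Qk_Q$ is therefore at most
\[C_\kappa\sum_{r\gtrsim\kappa s(\alpha)}\frac{s(\alpha)}r\leq C_\kappa,\]
where $r$ runs through the dyadic sides.
This bound holds no matter how near the arc is to a zero of $X$.

At the end, all cubes have side $r_0$, so the whole surface has complexity at most $C_\kappa$.
The weight of the final link is at most the number of arcs, and Lemma~\ref{lem:ribbon}(i) applies to it.
Altogether,
\begin{equation}\label{eq:merge}
\E\big|\Psi(L(\mathcal P_0))\big|\leq C_\kappa nN.
\end{equation}

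\medskip
Since $\Phi_n=\slk+\Psi$ and $\epsilon\leq\delta$, the estimates \eqref{eq:sl}, \eqref{eq:gather} and \eqref{eq:merge} give
\[\limsup_{N\to\infty}\E\Big|\frac{\Phi_n(L_N)}{N^2}-\Lk(\mu,\mu)\Big|\lesssim p(\kappa)+a(\mu)^2+C_\kappa\delta+o_\delta(1).\]
By \eqref{eq:p}, choosing first $\kappa$ and then $\delta$ small enough completes the proof.
\end{proof}

\end{document}
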